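\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\tp}{^{\mathsf T}}

\begin{document}

\title{The law of the longest increasing path in a strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L(n,w)$ be the largest number of points of a unit Poisson process on an increasing path from $(0,0)$ to $(n,n)$ that stays in the strip $|y-x|\le w$. Dey, Joseph and Peled found the exponents of its mean and variance, and a Gaussian limit, for $w=n^\gamma$ with $\gamma<\frac23$. We give an exact formula for the distribution of $L(n,w)$ for all $n$ and $w$. For $1\ll w\ll n^{2/3}$ we show that the mean is $2n-(\frac34+o(1))\,n/w$ and the variance is $(\frac{3\sqrt\pi}{8}+o(1))\,n/\sqrt w$. The fluctuations are Gaussian if and only if $w=o(n^{2/3})$. When $w$ is proportional to $n^{2/3}$ we obtain an explicit family of limit laws, which interpolates between the Gaussian and Tracy--Widom distributions.
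\end{abstract}

\maketitle

\section{Introduction}

Consider a Poisson process of unit intensity in the plane. A path is \emph{increasing} if both coordinates are non-decreasing along it, and its \emph{length} is the number of Poisson points it visits. Let $L_n$ be the largest length of an increasing path from $(0,0)$ to $(n,n)$. This is the Poissonized form of Ulam's problem on increasing subsequences. Baik, Deift and Johansson \cite{BDJ} proved that $(L_n-2n)/n^{1/3}$ converges to the GUE Tracy--Widom distribution $F_{\rm GUE}$. Johansson \cite{Joh} proved that longest paths wander a distance $n^{2/3+o(1)}$ from the diagonal.

Now confine the path to the strip $\{|y-x|\le w\}$ and call the largest length $L(n,w)$. For $w=n^\gamma$ with $0<\gamma<\frac23$, Dey, Joseph and Peled \cite{DJP} showed that
\[
\E L(n,w)=2n-n^{1-\gamma+o(1)},\qquad \var L(n,w)=n^{1-\frac\gamma2+o(1)},
\]
and that the fluctuations are Gaussian. They asked for the precise asymptotics of the variance and of the mean, and for the limit law when $w$ is a constant multiple of $n^{2/3}$ \cite[Open problems (1)--(3)]{DJP}. We answer these three questions.

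\begin{theorem}\label{thm:main}
Let $n\to\infty$ and $w=w(n)\ge1$, and write $L=L(n,w)$.
\begin{enumerate}
\item If $w\to\infty$ and $w=o(n^{2/3})$, then
\[
\E L=2n-\Big(\frac34+o(1)\Big)\frac nw,\qquad \var L=\Big(\frac{3\sqrt\pi}{8}+o(1)\Big)\frac n{\sqrt w}.
\]
\item $(L-\E L)/\sqrt{\var L}\Rightarrow N(0,1)$ if and only if $w=o(n^{2/3})$.
\item If $n/w^{3/2}\to\tau\in(0,\infty)$, then $(L-2n)/\sqrt w$ converges, in distribution and with all moments, to the law $F_\tau$ given by \eqref{eq:F} below.
\end{enumerate}
\end{theorem}

Section~\ref{sec:results} contains sharper statements, including the exact distribution of $L(n,w)$.

The idea of the proof is as follows. We discretize the plane and follow the passage times along a cross-section of the strip. Above this height function we place any number of non-intersecting walks, joined in pairs at the two walls. Their partition function is a polynomial in a fugacity $\zeta$, and away from the center line it is a martingale. As a function of the highest level allowed to the walks, it is a sum of exponentials indexed by sets of roots of a polynomial. Each coefficient in this sum turns out to be an eigenfunction of the growth process. The leading eigenfunction determines the Laplace transform of the length up to a small error, which gives the Gaussian regime. All the eigenfunctions together give the distribution function, as a constant term in $\zeta$.

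Geometric methods have determined several quantities for thin strips up to constant factors. Basu and Ganguly \cite{BG} did this for the variance in exponential last passage percolation. Basu and Bhatia \cite{BB} did it for the logarithm of the probability that a geodesic stays in a thin strip. Barraquand, Corwin and Yang \cite{BCY} described the stationary measure of geometric last passage percolation on a strip in terms of two walks; see also \cite{Bar}. Our pairs of walks are modeled on theirs, and the growth rate $\nu(w)$ below is the one their description suggests.

For the related totally asymmetric exclusion process with two open boundaries, the physics literature contains the diffusion constant \cite{DEM}, a formula for all long-time cumulants of the current \cite{LM}, the spectral gaps \cite{GP}, and corrections to the stationary regime \cite{Pro24}. Proposition~\ref{prop:laplace} is a rigorous finite-time counterpart, for our model, of the formula of Lazarescu and Mallick \cite{LM}. On a ring the crossover distribution is known, by work of Prolhac \cite{Pro16} and of Baik and Liu \cite{BL}; see \cite{BLL,ACS} for recent developments. Our formula has the same general shape as that of \cite{BL}, with different roots and a different derivation. We do not know of an earlier formula for the crossover distribution in a model with two walls. The idea of checking a backward equation through rank one changes of a killed random walk kernel comes from Matetski, Quastel and Remenik \cite{MQR}.

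\subsection{Notation and Main Results}\label{sec:results}

We use the coordinates $t=(x+y)/2$ and $s=(y-x)/2$. The strip is $\{|s|\le w/2\}$, and $L(n,w)$ refers to paths from $(0,0)$ to $(n,0)$. The \emph{rectangle of length $n$ and width $w$} is $R=[0,n]\times[-w/2,w/2]$. As in \cite{DJP}, $L^R$ is the largest length of an increasing path in $R$, and $L^R(\mathbf x,\mathbf y)$ is the largest length of such a path from $\mathbf x$ to $\mathbf y$.

With $I_j$ the modified Bessel functions, put
\[
\nu(w)=\frac{2I_2(4w)}{I_1(4w)},\qquad
\sigma(w)^2=3\,\frac{I_1(4w)I_3(8w)-I_2(4w)I_2(8w)}{I_1(4w)^3}.
\]
The standard expansion of $I_j$ at infinity gives
\begin{equation}\label{eq:asy}
\nu(w)=2-\frac3{4w}+O(w^{-2}),\qquad \sigma(w)^2=\frac{3\sqrt\pi}{8\sqrt w}\big(1+O(w^{-1})\big).
\end{equation}

\begin{theorem}\label{thm:gauss}
Let $w\ge1$ and $n\ge2w^{3/2}$, and let $X$ be $L(n,w)$ or $L^R$. For an absolute constant $C$,
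\[
|\E X-\nu(w)n|\le C\sqrt w,\qquad \big|\sqrt{\var X}-\sigma(w)\sqrt n\,\big|\le C\sqrt w .
\]
Moreover $(X-\nu(w)n)/(\sigma(w)\sqrt n)\Rightarrow N(0,1)$ whenever $n/w^{3/2}\to\infty$.
\end{theorem}

\begin{remark}
The questions in \cite{DJP} are posed in terms of the Euclidean length $\ell=\sqrt2n$ and width $W=\sqrt2w$. For $1\ll W\ll\ell^{2/3}$ we get
\[
\var L^R=\big(3\sqrt\pi\,2^{-13/4}+o(1)\big)\frac{\ell}{\sqrt W},\qquad
\E L^R=\sqrt2\,\ell-\frac{3\ell}{4W}+O\Big(\frac\ell{W^2}+\sqrt W\Big).
\]
This confirms the form of the variance proposed there. The proposed third term of the mean, of order $\ell^{1/2}W^{-1/4}$, is absent: our error is smaller when $\ell^{2/7}\ll W\ll\ell^{2/3}$.
\end{remark}

To state the exact formula, let
\[
b(u)=(u-u^{-1})\,e^{w(u+u^{-1})},\qquad \varphi_\zeta(u)=1+\zeta b(u).
\]
Let $M$ be the largest value of $|b|$ at the four critical points of $b$. Since $b$ is purely imaginary on the unit circle, $|b|\le M$ there. For $0<|\zeta|<1/M$ the zeros of $\varphi_\zeta$ are simple, and near the unit circle the principal logarithm has an expansion $\log\varphi_\zeta(u)=\sum_{j\in\mathbb Z}\kappa_ju^j$ with $\kappa_j=\kappa_j(\zeta)$. Let $Z_\zeta$ be the set of zeros of $\varphi_\zeta$ in $0<|u|<1$. For $u\in Z_\zeta$ and $v\in Z_{-\zeta}$ define
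\[
f_\zeta(u)=\frac{u^ke^{n(u^{-1}-u)}}{\varphi_\zeta'(u)}\exp\Big(\kappa_0+2\sum_{j\ge1}\kappa_ju^j\Big),\qquad K_\zeta(u,v)=\frac{f_\zeta(u)}{1-uv}.
\]
Fredholm determinants are understood as their absolutely convergent series:
\begin{equation}\label{eq:series}
\det(I-K_\zeta K_{-\zeta})=\sum_{p\ge0}(-1)^p\sum_{\substack{U\subset Z_\zeta,\ V\subset Z_{-\zeta}\\|U|=|V|=p}}\det\Big[\frac1{1-uv}\Big]_{U\times V}^2\prod_{u\in U}f_\zeta(u)\prod_{v\in V}f_{-\zeta}(v).
\end{equation}

\begin{theorem}\label{thm:exact}
For all $n,w>0$, all integers $k\ge0$ and any $0<r<1/M$,
\[
\pr\big(L(n,w)\le k\big)=\oint_{|\zeta|=r}\exp\Big(k\kappa_0-n(\kappa_1+\kappa_{-1})+\sum_{j\ge1}j\kappa_j\kappa_{-j}\Big)\det(I-K_\zeta K_{-\zeta})\frac{d\zeta}{2\pi i\zeta}.
\]
\end{theorem}

The critical law is the scaling limit of this formula. For $|\xi|=1$ let
\[
g_\xi(y)=\log\big(1-i\xi ye^{-y^2}\big),\qquad \hat g_\xi(r)=\frac1{2\pi}\int_{\mathbb R}g_\xi(y)e^{iry}\,dy,
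\]
and let $\mathcal Z_\xi=\{\eta:\xi\eta e^{\eta^2}=1,\ \Rea\eta>0\}$. For $\eta\in\mathcal Z_\xi$ and $\eta'\in\mathcal Z_{-\xi}$ let
\[
\mathcal K_\xi(\eta,\eta')=\frac{\exp\big(\frac\tau3\eta^3-x\eta+2\int_0^\infty\hat g_\xi(r)e^{-r\eta}\,dr\big)}{(2\eta+\eta^{-1})(\eta+\eta')}.
\]
Define
\begin{equation}\label{eq:F}
F_\tau(x)=\oint_{|\xi|=1}\exp\Big(x\hat g_\xi(0)-\tau\hat g_\xi''(0)+\int_0^\infty r\hat g_\xi(r)\hat g_\xi(-r)\,dr\Big)\det(I-\mathcal K_\xi\mathcal K_{-\xi})\frac{d\xi}{2\pi i\xi}.
\end{equation}

\begin{theorem}\label{thm:crit}
For each $\tau>0$, $F_\tau$ is a continuous distribution function and is not Gaussian. Let $\chi_\tau$ have law $F_\tau$. If $w\to\infty$ and $n/w^{3/2}\to\tau$, then $(L(n,w)-2n)/\sqrt w\Rightarrow\chi_\tau$, and all moments converge. Furthermore
\[
\frac{\chi_\tau}{\tau^{1/3}}\Rightarrow F_{\rm GUE}\quad(\tau\to0),\qquad
\frac{\chi_\tau+3\tau/4}{(3\sqrt\pi\,\tau/8)^{1/2}}\Rightarrow N(0,1)\quad(\tau\to\infty).
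\]
\end{theorem}

Section~\ref{sec:prelim} collects known results and two elementary lemmas. Section~\ref{sec:discrete} solves the discrete model, and Section~\ref{sec:exact} deduces Theorem~\ref{thm:exact}. Section~\ref{sec:blocks} estimates the Laplace transform and the lengths in blocks of critical shape. Theorem~\ref{thm:gauss} is proved in Section~\ref{sec:gauss}, and Theorems~\ref{thm:crit} and~\ref{thm:main} in Section~\ref{sec:crit}. The letters $c,C$ stand for positive constants whose values may vary, and $\|\cdot\|_p$ is the $L^p$ norm.

\section{Preliminaries}\label{sec:prelim}

\subsection{Unrestricted paths}
The maps $(x,y)\mapsto(cx,y/c)$ preserve the Poisson law and the class of increasing paths. Hence the largest length of a path from $(0,0)$ to $(t,s)$, with $|s|\le t$, has the law of $L_{\sqrt{t^2-s^2}}$. We quote two further facts.

\begin{lemma}\label{lem:known}
\begin{enumerate}
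\item \textup{(\cite{BDJ}; see \cite[Lemma 2.1]{DJP})} As $t\to\infty$, $(L_t-2t)/t^{1/3}\Rightarrow F_{\rm GUE}$. For $p\ge1$ and $t\ge\frac14$ we have $\|L_t-2t\|_p\le C(p)t^{1/3}$.
\item \textup{(\cite[Theorem 11.1]{BSS})} If $n\to\infty$ and $w/n^{2/3}\to\infty$, then $\pr(L(n,w)\ne L_n)\to0$.
\end{enumerate}
\end{lemma}

\subsection{Determinants and Pfaffians}
We write $A_{X,Y}$ for the submatrix with rows $X$ and columns $Y$, and $A_Y=A_{Y,Y}$. Pfaffians of odd size are $0$, and empty Pfaffians and determinants are $1$. We use the Lindstr\"om--Gessel--Viennot determinant for non-intersecting paths (see \cite{Ste}), and the minor summation formula \cite{IW}: for antisymmetric $J$,
\begin{equation}\label{eq:minor}
\sum_{X:\,|X|=|Y|}\Pf J_X\,\det A_{X,Y}=\Pf(A\tp JA)_Y .
\end{equation}
We also use Widom's formula \cite[Theorem 2.8]{BoG}. Suppose $\varphi(u)=\sum_{|j|\le d}\varphi_ju^j$ has $2d$ distinct nonzero zeros. For a set $S$ of $d$ zeros let $\lambda_S=(-1)^d\varphi_d\prod_{u\in S}u$. Then
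\begin{equation}\label{eq:widom}
\det[\varphi_{y-x}]_{x,y=1}^k=\sum_S c_S^\circ\lambda_S^k,\qquad c^\circ_S=\prod_{v\in S,\ u\notin S}\Big(1-\frac uv\Big)^{-1}.
\end{equation}

In the next lemma, $d\times d$ matrices are truncated or padded with zeros to size $k\times k$.

\begin{lemma}\label{lem:grass}
Let $P^-,P^+$ be antisymmetric $d\times d$ matrices and let $\zeta\in\mathbb C$. There are finitely many $d\times d$ matrices $Q_j$ and numbers $t_j$ such that, for every $k\ge0$ and every antisymmetric $k\times k$ matrix $B$,
\[
\sum_{Y\subset[1,k]}\zeta^{|Y|}\Pf(B+P^-)_Y\Pf(B+P^+)_Y=\sum_jt_j\det(I+\zeta B+Q_j).
\]
\end{lemma}

\begin{proof}
Take anticommuting variables $\alpha_y,\beta_y$ for $y\le k$. The left side is the coefficient of $\prod_y\alpha_y\beta_y$ in
\[
\exp\Big(\alpha\tp\beta+\frac\zeta2\alpha\tp(B+P^-)\alpha-\frac\zeta2\beta\tp(B+P^+)\beta\Big).
\]
Put $\bar\psi=(\alpha-\beta)/\sqrt2$ and $\psi=(\alpha+\beta)/\sqrt2$, so that $\bar\psi_y\psi_y=\alpha_y\beta_y$. The exponential becomes $\exp(\bar\psi\tp(I+\zeta B)\psi)\,\Pi$, where $\Pi$ is a polynomial in $\bar\psi_y,\psi_y$, $y\le d$, that does not depend on $B$. When $k<d$, the variables of $\Pi$ with $y>k$ are set to zero.

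Only the monomials of $\Pi$ with equally many $\bar\psi$'s and $\psi$'s contribute. The coefficients of these monomials in $\exp(\bar\psi\tp Q\psi)$ are, up to sign, the minors of $Q$, which are linearly independent functions of $Q$. So the contributing part of $\Pi$ can be written as $\sum_jt_j\exp(\bar\psi\tp Q_j\psi)$. Finally, for any matrix $\Phi$ the coefficient of $\prod_y\bar\psi_y\psi_y$ in $\exp(\bar\psi\tp\Phi\psi)$ is $\det\Phi$.
\end{proof}

\subsection{The functions $\nu$ and $\sigma$}
Let $\av{\cdot}$ denote the average over $\theta\in[-\pi,\pi]$, and let
\[
H(\theta)=|b(e^{i\theta})|^2=4\sin^2\theta\;e^{4w\cos\theta}.
\]

\begin{lemma}\label{lem:bessel}
We have $\av H=I_1(4w)/w$ and
\[
\nu=\frac{\av{2\cos\theta\,H}}{\av H},\qquad \sigma^2=\frac{2\av{(2\cos\theta-\nu)H^2}}{\av H^2}>0 .
\]
Uniformly in $w\ge\frac12$, we have $2-\nu\le C/w$, $\ \max H\asymp\sqrt w\,\av H$ and $\sigma^2\asymp w^{-1/2}$.
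\end{lemma}

\begin{proof}
The identities follow from $\av{\sin^2\theta\,e^{x\cos\theta}}=I_1(x)/x$, $\av{\sin^4\theta\,e^{x\cos\theta}}=3I_2(x)/x^2$ and $(x^{-j}I_j)'=x^{-j}I_{j+1}$.

For positivity let $f(x)=I_2(x)/I_1(x)$ and $g(x)=I_3(2x)/I_2(2x)$. We must show that $g>f$. This holds near $0$, where $f\sim x/4$ and $g\sim x/3$. The Bessel recurrences give $f'=1-3f/x-f^2$ and $g'=2-5g/x-2g^2$. Also $f'>0$, since $f'$ is the variance of $\cos\theta$ under the density proportional to $\sin^2\theta\,e^{x\cos\theta}$. At a first point where $g=f$ we would have $g'-f'=f'+f/x>0$, which is impossible.

The uniform estimates follow from \eqref{eq:asy}, Laplace's method and continuity.
\end{proof}

\section{Exact Solution of a Discrete Model}\label{sec:discrete}

\subsection{Cuts and profiles}
Fix $a\in(0,1)$ and an integer $N\ge1$, and set $d=N+1$. For $(i,j)\in\mathbb Z^2$ with $|i-j|\le N$, mark the unit square with upper right corner $(i,j)$ with probability $a^2$, independently. Let $\omega(i,j)$ be the indicator of the mark. A \emph{chain} is a sequence of marked squares that is strictly increasing in both coordinates. This is the model of \cite{Sep}, restricted to a strip. Longest chains are computed by the recursion
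\begin{equation}\label{eq:rec}
G(i,j)=\max\{G(i-1,j),\ G(i,j-1),\ G(i-1,j-1)+\omega(i,j)\},
\end{equation}
where vertices outside the strip are omitted.

A \emph{cut} is a lattice path $(\gamma_r)_{r=-N}^N$ with $\gamma_r$ on the line $i-j=r$ and with steps $(1,0)$ or $(0,-1)$. A \emph{profile} on it is a function $h:\{-N,\dots,N\}\to\mathbb Z$ whose increments lie in $\{0,1\}$ on right steps and in $\{0,-1\}$ on down steps. We call the values of a profile \emph{levels}. Its weight is $a^q$, where $q$ is the number of nonzero increments.

A \emph{flip at $r$} is allowed when every neighbor of $\gamma_r$ in the cut is $\gamma_r+(1,0)$ or $\gamma_r+(0,1)$. It replaces $\gamma_r$ by $\gamma_r+(1,1)$, and $h(r)$ by $\max\{h(r-1),h(r+1),h(r)+\omega\}$. Here $\omega$ is the mark indicator of the square crossed, and a missing neighbor is omitted. The result is a profile $h'$ on the new cut. Successive flips carry out \eqref{eq:rec}. Translating a cut by $(m,m)$ takes $m$ flips at each $r$.

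A \emph{pair} consists of two profiles $\spp<\spp'$ with $\spp'=\spp+1$ at $r=\pm N$. Its weight is $\zeta^2$ times the product of their weights. For $k\ge h(0)$, let $W_k(h)$ be the total weight of all families of pairs, including the empty family, such that
\[
h<\spp_1<\spp_1'<\dots<\spp_q<\spp_q'\quad\text{everywhere},\qquad \spp_q'(0)\le k .
\]
The weight of a family is the product of the weights of its pairs. Clearly $W_{k+1}(h+1)=W_k(h)$, and
\begin{equation}\label{eq:deg}
W_k(h)\text{ is a polynomial in $\zeta$ with constant term $1$ and degree at most }k-h(0).
\end{equation}

Let
\[
b_a(u)=(u-u^{-1})(1+au)^N(1+a/u)^N,\qquad \varphi=1+\zeta b_a=\sum_{|j|\le d}\varphi_ju^j .
\]
Let $B$ be the antisymmetric Toeplitz matrix whose $(x,y)$ entry is the coefficient of $u^{y-x}$ in $b_a$.

\begin{lemma}\label{lem:pf}
Let $h(0)=0$. There are antisymmetric matrices $M^\pm=B+P^\pm$, indexed by the positive integers and with $P^\pm$ supported on $[1,d]^2$, such that for all $k\ge0$
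\[
W_k(h)=\sum_{Y\subset[1,k]}\zeta^{|Y|}\Pf M^-_Y\,\Pf M^+_Y .
\]
If the constraint $h<\spp_1$ is replaced by $0<\spp_1(0)$, the sum is $\det(I+\zeta B)_{[1,k]}$.
\end{lemma}

\begin{proof}
Let $J(x,x+1)=1=-J(x+1,x)$, with all other entries zero. Then $\Pf J_X$ is $1$ if $X$ is a disjoint union of sets $\{x,x+1\}$, and $0$ otherwise. Let $A^\pm(x,y)$ be the total weight of profiles on the half cut between $0$ and $\pm N$ that stay strictly above $h$, with level $x$ at $\pm N$ and level $y$ at $0$. Two profiles cannot cross without meeting. So the path determinant and \eqref{eq:minor} give the formula with $M^\pm=(A^\pm)\tp JA^\pm$.

Without the constraint, $A^\pm$ is a product of $N$ Toeplitz matrices with symbols $1+au^{\pm1}$, and then $M^\pm=B$. Since $(\Pf B_Y)^2=\det B_Y$, this gives the last claim.

The difference $M^\pm-B$ at $(y,y')$ comes from two half profiles that have levels $y,y'$ at the center and adjacent levels at the wall, and of which at least one is $\le h$ somewhere. Going outward, suppose that profiles may rise on $q$ steps and fall on the other $N-q$. A profile that is $\le h$ somewhere has level at most $q$ at the wall. Both wall levels are then at most $q+1$, so $y,y'\le q+1+(N-q)=d$.
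\end{proof}

\subsection{The effect of a flip}
Let $e_y$ be the standard basis vectors, and let $\Gamma e_y=e_y+ae_{y+1}$. Define an isometry $T=T_k:\mathbb R^k\to\ell^2(\{1,2,\dots\})$ by
\[
Te_y=e_y\quad(y<k),\qquad Te_k=\sqrt{1-a^2}\sum_{j\ge0}(-a)^je_{k+j}.
\]
Note that $\Gamma Te_k=\sqrt{1-a^2}\,e_k$.

\begin{lemma}\label{lem:flip}
Let $h(0)=0$ and $k\ge2$, and let $h'$ result from a flip at $r$. If $r\ne0$, then $\E W_k(h')=W_k(h)$. If $r=0$, then
\[
\E W_k(h')=\sum_{Y\subset[1,k]}\zeta^{|Y|}\Pf(T\tp M^-T)_Y\,\Pf(T\tp M^+T)_Y .
\]
\end{lemma}

\begin{proof}
\emph{Flips in the interior.} Let $|r|<N$. For $x>h(r-1)$ and $x'>h(r+1)$, let $K(x,x')$ be the weight of passing from level $x$ at $r-1$ to level $x'$ at $r+1$ while staying above the height at $r$. The two steps adjacent to $r$ enter $W_k$ linearly, through the minors of $K$.

Without the constraint at $r$, this kernel is the same before and after the flip. It is the matrix $K^\circ$ with $1+a^2$ on the diagonal and $a$ next to it. The intermediate level is at least $\max(x,x')-1$ before the flip and at least $\max(x,x')$ after it. So the constraint matters only if $h(r-1)=h(r)=h(r+1)=l$, say. In that case
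\[
K=K^\circ-a^2e_{l+1}e_{l+1}\tp\quad\text{before the flip},\qquad K=K^\circ-\omega\,e_{l+1}e_{l+1}\tp\quad\text{after it}.
\]
Minors are affine in each entry, and $\E\omega=a^2$. This proves the claim for $0<|r|<N$.

For $r=0$ we must also impose that the level at the new center is at most $k$. This restricts the kernel to $x,x'\le k$ and changes its $(k,k)$ entry to $1$. The expected kernel is then the restriction to $x>h(-1)$, $x'>h(1)$ of
\[
\sum_{y=1}^{k-1}(\Gamma e_y)(\Gamma e_y)\tp+(1-a^2)e_ke_k\tp=(\Gamma T)(\Gamma T)\tp .
\]
On the old cut, the last step of each half cut is given by $\Gamma$. So the Cauchy--Binet formula and \eqref{eq:minor} give the stated expression.

\emph{Flips at a wall.} Let $r=\pm N$, and let $l$ be the height at the neighboring vertex. By \eqref{eq:minor}, the step at the wall enters $W_k$ linearly through the Pfaffians of the matrix $[\mathbf v_y\tp J\mathbf v_{y'}]_{y,y'>l}$. Here $\mathbf v_y=e_y+ae_{y-1}$ before the flip and $\mathbf v_y=e_y+ae_{y+1}$ after it, with the levels not above the height at the wall deleted.

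Without deletions, both matrices have entries $1+a^2$, $a$ and $0$ for $y'-y=1$, $2$ and $\ge3$ respectively. Deletions occur only if $h(r)=l$. They change only the $(l+1,l+2)$ entry and its transpose. That entry decreases by $a^2$ before the flip and by $\omega$ after it. Pfaffians are affine in this entry, so the expectations agree.
\end{proof}

\subsection{Expansion over the roots}
For $\zeta\neq0$, let $S$ range over the $d$-element sets of zeros of $\varphi$. Keep $\lambda_S$ as in \eqref{eq:widom}, where now $\varphi_d=\zeta a^N$, and put
\begin{equation}\label{eq:Lambda}
\Lambda_S=\frac1{\lambda_S}\prod_{u\in S}\frac{u+a}{u+a^{-1}} .
\end{equation}
This is finite because $\varphi(-1/a)=1$.

\begin{lemma}\label{lem:roots}
Suppose the zeros of $\varphi$ are simple. Let $\Phi=I+\zeta B+Q$ be indexed by the positive integers, with $Q$ supported on $[1,d]^2$. There are numbers $c_S$ such that
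\[
\det\Phi_{[1,k]}=\sum_Sc_S\lambda_S^k\quad(k\ge0),\qquad \det(T\tp\Phi T)=\sum_Sc_S\Lambda_S\lambda_S^k\quad(k>2d).
\]
\end{lemma}

\begin{proof}
The last nonzero entry in row $x$ is $\Phi(x,x+d)=\varphi_d$. So $\Phi\psi=0$ has unique solutions $\psi^{(1)},\dots,\psi^{(d)}$ whose first $d$ coordinates form the identity matrix. The rows $x>d$ show that $\psi^{(i)}_x=\sum_uA_{iu}u^x$ for all $x\ge1$, for some matrix $A$. The sum is over the zeros of $\varphi$.

Let $\ell_1,\dots,\ell_d$ be linear forms in $\psi_1,\dots,\psi_{p+d}$. Consider the square matrix made of the first $p$ rows of $\Phi$ followed by these forms. Multiply it on the right by the unitriangular matrix with columns $\psi^{(1)},\dots,\psi^{(d)},e_{d+1},\dots,e_{p+d}$. This shows that its determinant is
\begin{equation}\label{eq:transfer}
\big((-1)^d\varphi_d\big)^p\det\big[\ell_j(\psi^{(i)})\big]=\big((-1)^d\varphi_d\big)^p\sum_S\det[A_{iu}]_{u\in S}\,\det\big[\ell_j\big((u^x)_x\big)\big]_{u\in S}.
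\end{equation}
Taking $p=k$ and $\ell_j=\psi_{k+j}$ gives the first formula, with $c_S=\det[A_{iu}]_{u\in S}\det[u^j]_{u\in S,\,1\le j\le d}$.

For the second formula, write $B=\Gamma\tp B'\Gamma$ on $\mathbb Z$. Here $B'$ has symbol $b_a(u)/((1+au)(1+a/u))$ and bandwidth $d-1$. Take $p=k-1$ and
\[
\ell_1=\psi_k+(1-a^2)\zeta(B'\Gamma\psi)_k,\qquad \ell_{j+1}=(\Gamma\psi)_{k+j}\quad(1\le j<d).
\]
The range of $T$ consists of the $\psi$ with $(\Gamma\psi)_y=0$ for $y>k$. It is parametrized by $\psi_1,\dots,\psi_k$, and on it
\[
\ell_1=(1-a^2)\sum_{j\ge0}(-a)^j(\Phi\psi)_{k+j}.
\]
Make the unitriangular change of variables to $\psi_1,\dots,\psi_k,\ell_2,\dots,\ell_d$. It shows that the determinant in \eqref{eq:transfer} equals $\det(T\tp\Phi T)$.

Now evaluate the forms at $\psi_x=u^x$, using $\zeta b_a(u)=-1$:
\[
\ell_1=\frac{u^k(u+a)}{1+au}\cdot a,\qquad \ell_{j+1}=\frac{u^k(u+a)}{1+au}\cdot u^{j-1}(1+au).
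\]
The last factors are polynomials of degrees $0,\dots,d-1$, each with leading coefficient $a$. Hence \eqref{eq:transfer} equals $\sum_Sc_S\lambda_S^{k-1}\prod_{u\in S}\frac{u+a}{u+a^{-1}}$, as required.
\end{proof}

Call $\zeta\ne0$ \emph{generic} if the zeros of $\varphi$ are simple and the numbers $\lambda_S$ are distinct.

\begin{lemma}\label{lem:generic}
All but finitely many $\zeta$ are generic.
\end{lemma}

\begin{proof}
The rational function $b_a$ has degree $2d$. Its critical points other than zeros and poles are given by
\[
y(1+a^2+ay)+Na(y^2-4)=0,\qquad y=u+u^{-1}.
\]
This equation has one root in $(-2,2)$ and one in $(-a-a^{-1},-2)$. So there are four such critical points, all simple. Since $b_a(1/u)=-b_a(u)$, their critical values are $\pm ic_1$ and $\pm c_2$ with $c_1,c_2>0$. Therefore the monodromy group of $b_a$ contains a transposition, and every fiber over $\mathbb C\setminus\{0\}$ has at least $2d-1$ points.

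We claim that this group is primitive. Otherwise, by L\"uroth's theorem, $b_a=f\circ g$ with rational $f,g$ of degree at least $2$. A critical value of $f$ outside $\{0,\infty\}$ would give a fiber of $b_a$ with at most $2d-2$ points. So $f$ is branched only over $0$ and $\infty$, and is totally ramified there. This contradicts the simple zero of $b_a$ at $1$. By Jordan's theorem, a primitive group containing a transposition is the full symmetric group.

Suppose that $\lambda_S=\lambda_{S'}$ identically on some disc, with $S\ne S'$. Continue analytically along a loop that transposes some $u\in S\setminus S'$ and $v\in S'\setminus S$. This gives $u^2=v^2$, so $v=-u$ identically and $b_a$ is even. But $b_a(-a)=0\ne b_a(a)$. Hence $\prod_{S\ne S'}(\lambda_S-\lambda_{S'})$, which is a Laurent polynomial in $\zeta$, is not identically zero.
\end{proof}

\begin{proposition}\label{prop:eigen}
Let $\zeta$ be generic. For every profile $h$ on any cut there are unique numbers $c_S(h)$ such that
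\[
W_k(h)=\sum_Sc_S(h)\lambda_S^k\qquad\text{for all }k\ge h(0).
\]
Under a flip at $r$, $\E c_S(h')=c_S(h)$ if $r\ne0$, and $\E c_S(h')=\Lambda_Sc_S(h)$ if $r=0$.
\end{proposition}

\begin{proof}
We may assume $h(0)=0$. The expansion follows from Lemmas~\ref{lem:pf}, \ref{lem:grass} and~\ref{lem:roots}. For $k>2d$ we have $T\tp M^\pm T=T\tp BT+P^\pm$ and $T\tp(I+\zeta B+Q_j)T=I+\zeta T\tp BT+Q_j$. So Lemma~\ref{lem:grass} applies to the expression in Lemma~\ref{lem:flip} with the same $t_j$ and $Q_j$. For a flip at $0$ and all large $k$, it gives $\E W_k(h')=\sum_Sc_S(h)\Lambda_S\lambda_S^k$. For the other flips, $\E W_k(h')=W_k(h)$. Since the $\lambda_S$ are distinct and nonzero, we may compare coefficients.
\end{proof}

\subsection{The distribution function}
Let $G_m$ be the length of a longest chain among the squares with $1\le i,j\le m$ and $|i-j|\le N$.

\begin{proposition}\label{prop:law}
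For $m,k\ge0$, the sum $\sum_Sc_S^\circ\Lambda_S^m\lambda_S^k$ is a Laurent polynomial in $\zeta$. Its constant term is $\pr(G_m\le k)$.
\end{proposition}

\begin{proof}
Define $D_k(h)=\sum_Sc_S(h)\lambda_S^k$ for \emph{all} $k\in\mathbb Z$. We claim that $D_k(h)$ is a Laurent polynomial whose constant term is $\mathbf 1\{h(0)\le k\}$. For $k\ge h(0)$ this follows from \eqref{eq:deg}.

For smaller $k$, consider $x_k=\zeta^{h(0)-k}D_k(h)$. This sequence satisfies the linear recurrence with characteristic polynomial $\prod_S(X-\lambda_S/\zeta)$. The elementary symmetric functions of the zeros of $\varphi$ lie in $\mathbb C[\zeta^{-1}]$, and the product of the zeros is $-1$. So the coefficients of the recurrence lie in $\mathbb C[\zeta^{-1}]$, and the lowest one is a nonzero constant. By \eqref{eq:deg}, $x_k\in\mathbb C[\zeta^{-1}]$ for all $k\ge h(0)$. Running the recurrence backward gives the same for every $k$. Thus for $k<h(0)$, $D_k(h)$ contains only negative powers of $\zeta$. This proves the claim.

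Start from the cut $\gamma_r=(r,0)$ for $r\le0$ and $\gamma_r=(0,-r)$ for $r\ge0$, with the profile $h(r)=-|r|$. Every profile with $\spp(0)>0$ lies above $h$. So $c_S(h)=c_S^\circ$, by Lemma~\ref{lem:pf} and \eqref{eq:widom}. The recursion \eqref{eq:rec} preserves the bound $G(i,j)\le\min(i,j)$, so $G$ vanishes on the positive axes. Hence the profile $h_m$ on the cut translated by $(m,m)$ has $h_m(0)=G_m$. By Proposition~\ref{prop:eigen},
\[
\E D_k(h_m)=\sum_Sc_S^\circ\Lambda_S^m\lambda_S^k .
\]
The expectation is a finite sum, and we take constant terms.
\end{proof}

\section{Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

Take $a=w/N$ and $m=\lfloor n/a\rfloor$, rescale the lattice by $a$, and let $N\to\infty$. The marked squares converge to the Poisson process in the strip. Almost surely its points have distinct coordinates and avoid any given line, so $G_m\Rightarrow L(n,w)$. Also $b_a\to b$ locally uniformly on $\mathbb C\setminus\{0\}$.

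\emph{Step 1: the leading term.} Suppose that $\Rea\varphi>0$ on the unit circle. This holds if $\zeta$ is real, or if $|\zeta|=r$ and $N$ is large. Then $\varphi$ has $d$ zeros inside the circle and $d$ outside. Call these sets $Z^a_\zeta$ and $O$. Write $\log\varphi=\sum_j\kappa^a_ju^j$ on the circle. Then $\varphi=\lambda_O\varphi_+\varphi_-$, where
\[
\varphi_+(u)=\prod_{v\in O}\Big(1-\frac uv\Big)=e^{\sum_{j\ge1}\kappa_j^au^j},\qquad
\varphi_-(u)=\prod_{v\in Z_\zeta^a}\Big(1-\frac vu\Big)=e^{\sum_{j\ge1}\kappa^a_{-j}u^{-j}}
\]
for $|u|\le1$ and $|u|\ge1$ respectively. Since $\varphi(-1/a)=1$, \eqref{eq:Lambda} gives $\Lambda_O=\varphi_+(-a)\varphi_-(-1/a)$. Thus
\begin{equation}\label{eq:lead}
\lambda_O=e^{\kappa^a_0},\qquad \Lambda_O=e^{\sum_{j\ge1}(-a)^j(\kappa_j^a+\kappa_{-j}^a)},\qquad c_O^\circ=e^{\sum_{j\ge1}j\kappa^a_j\kappa^a_{-j}}.
\end{equation}
As $N\to\infty$ we have $\kappa_j^a\to\kappa_j$, with uniform exponential decay in $|j|$. In particular $\Lambda_O^m\to e^{-n(\kappa_1+\kappa_{-1})}$, and $c_O^\circ\Lambda_O^m\lambda_O^k$ converges to the exponential factor in the theorem.

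\emph{Step 2: the other terms.} Each $S$ is obtained from $O$ by removing a set $V\subset O$ and adding a set $U\subset Z^a_\zeta$ of the same size. Cancel the common factors in \eqref{eq:widom} and use Cauchy's determinant. This gives
\[
\frac{c_S^\circ}{c_O^\circ}=\det\Big[\frac1{u-v}\Big]^2_{U\times V}\ \prod_{u\in U}\frac{\lambda_O\varphi_+(u)^2}{\varphi'(u)}\prod_{v\in V}\frac{\lambda_O\varphi_-(v)^2}{\varphi'(v)} .
\]
The substitution $u\mapsto1/u$ turns $1+\zeta b_a$ into $1-\zeta b_a$. So it maps $O$ onto $Z^a_{-\zeta}$, and $\kappa^a_{-j}(\zeta)=\kappa_j^a(-\zeta)$. Replace each $v$ by $1/v$. The powers of $v$ arising from $\varphi'(v)$ and from the determinant cancel, leaving one minus sign for each $v$. Therefore $\sum_Sc_S^\circ\Lambda_S^m\lambda_S^k$ equals $c_O^\circ\Lambda_O^m\lambda_O^k$ times the series \eqref{eq:series}, with $Z_\zeta$ replaced by $Z_\zeta^a$ and $f_\zeta$ replaced by
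\[
f^a_\zeta(u)=u^k\Big(\frac{1+a/u}{1+au}\Big)^m\frac{\lambda_O\varphi_+(u)^2}{\varphi'(u)}.
\]
By Proposition~\ref{prop:law}, the average of this expression over $|\zeta|=r$ is $\pr(G_m\le k)$.

\emph{Step 3: the limit.} Suppose that in a series of the form \eqref{eq:series} the entries of the determinants, and the two sums of absolute weights, are bounded by $A$. By Hadamard's inequality the $p$th term is at most $p^pA^{4p}/(p!)^2$. So it suffices to bound the entries, to prove convergence of the individual zeros and weights, and to show that the sums of absolute weights have uniformly small tails. All bounds below are uniform on $|\zeta|=r$.

The zeros stay away from the unit circle, so the entries are bounded. By Hurwitz's theorem, the zeros outside any neighborhood of $0$ converge to the simple zeros of $\varphi_\zeta$, and their weights converge to $f_\zeta$.

Now let $u$ be a zero with $|u|\le\varepsilon$, where $\varepsilon$ and $a$ are small. The equation $\zeta b_a(u)=-1$ gives $|1+a/u|^N\le C$, hence $|1+a/u|^m\le C$. It also gives
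\[
\varphi'(u)=-\frac{b_a'(u)}{b_a(u)}=\frac w{u(u+a)}+O\Big(\frac1{|u|}\Big).
\]
Hence $|f_\zeta^a(u)|\le C|u|(|u|+a)$. We have $\log|\varphi(u)|\le C/|u|$ in the unit disc, and $\varphi$ has winding number zero on the unit circle. So by Jensen's formula there are at most $C/\delta$ zeros in $\delta\le|u|<1$. There are $N+1$ zeros in the disc altogether. Therefore
\[
\sum_{|u|\le\varepsilon}|f_\zeta^a(u)|\le C\varepsilon+Ca(N+1)\varepsilon\le C\varepsilon .
\]
The theorem follows by bounded convergence. \qed

\section{The Laplace Transform and Bounds in Blocks}\label{sec:blocks}

For $z>0$ let
\[
\mu(z)=\tfrac12\av{\log(1+zH)},\qquad \Psi(z)=\av{\cos\theta\,\log(1+zH)} .
\]
The function $\mu$ increases from $0$ to $\infty$.

\begin{proposition}\label{prop:laplace}
Let $R$ have length $n>0$ and width $w>0$. Let $X$ be either $L^R$ or the largest length of a path in $R$ starting at a given corner of the side $t=0$. Then for all $z>0$,
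\[
\big|\log\E e^{-\mu(z)X}+n\Psi(z)\big|\le Cz\av H\sqrt w .
\]
\end{proposition}

\begin{proof}
Work in the discrete model with $\zeta=\sqrt z$ generic, on the zigzag cut with $i+j\in\{0,1\}$ and on its translates. The eigenvalue $\lambda_O$ has strictly the largest modulus, so $c_O(h)=\lim_k\lambda_O^{-k}W_k(h)$. Let $\Theta$ be the sum, over all pairs $(\spp,\spp')$ modulo vertical shifts, of the product of the weights of $\spp$ and $\spp'$ times $\max\spp-\min\spp$.

Let $h$ attain its maximum $l$ at $r_*$. A pair that lies above $h$ but not above the constant profile $l$ satisfies $\min\spp\le l<\spp(r_*)$. The total weight of such pairs is at most $z\Theta$. Split a family into these pairs and the rest, and drop all non-intersection constraints involving the former. This gives
\[
W_k(l)\le W_k(h)\le e^{z\Theta}W_k(l).
\]
The same argument gives $\det(I+\zeta B)_{[1,k]}\le e^{z\Theta}W_k(0)$, so $c_O(0)>0$ by \eqref{eq:lead}. Consequently
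\[
1\le \frac{c_O(h)}{c_O(0)\,\lambda_O^{-\max h}}\le e^{z\Theta}.
\]
Start from a profile $h_0$ with maximum $0$, and let $h_m$ be the profile on the cut translated by $(m,m)$. Proposition~\ref{prop:eigen} gives $\E c_O(h_m)=\Lambda_O^mc_O(h_0)$, and therefore
\begin{equation}\label{eq:sandwich}
\big|\log\E\lambda_O^{-\max h_m}-m\log\Lambda_O\big|\le z\Theta .
\end{equation}
By continuity this holds for all $z>0$.

Let $N\to\infty$ as in Section~\ref{sec:exact}. If $h_0\equiv0$, then $\max h_m\Rightarrow L^R$. For the other choice of $X$, take the lowest profile that vanishes at the given wall. It drops by one every two steps. Since the total number of marks is tight, only starting vertices within $O(1)$ steps of the wall matter, and again $\max h_m\Rightarrow X$. By \eqref{eq:lead} and the symmetry $\theta\mapsto-\theta$, we have $\log\lambda_O\to\mu(z)$ and $m\log\Lambda_O\to-n\Psi(z)$.

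It remains to bound $\Theta$. Omitting the factor $\zeta^2$, the pairs with $q$ jumps in total have weight at most $(4w)^q/q!$ modulo shifts, so we may pass to the limit for each $q$ separately. In the limit no two jumps coincide, and the four types of jump are spread uniformly, each with total mass $w$. The difference $\spp'-\spp-1$ follows a Dyck path, of $2j$ steps say. The total weight for a given $j$ is
\[
p_j=\frac{w^{2j}}{(2j)!}\,4^j\,\frac1{j+1}\binom{2j}j=\frac{(2w)^{2j}}{j!\,(j+1)!}.
\]
Given $j$, the Dyck path is uniform and $\spp+\spp'$ follows a simple random walk. Both have expected range at most $C\sqrt j$; for the Dyck path see \cite{dBKR}. Finally $\sum p_j=\av H/2$ and $\sum jp_j=w\nu\sum p_j\le 2w\sum p_j$. By the Cauchy--Schwarz inequality, $\limsup\Theta\le C\av H\sqrt w$.
\end{proof}

\begin{lemma}\label{lem:block}
Fix $K,p\ge1$. Let $R$ have width $w\ge1$ and length $t\ge2w$, with $K^{-1}\le t/w^{3/2}\le K$. For all points $\mathbf x$ and $\mathbf y$ on its left and right sides,
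\[
\|L^R-2t\|_p+\|L^R(\mathbf x,\mathbf y)-2t\|_p\le C(K,p)\sqrt w .
\]
\end{lemma}

\begin{proof}
Since $L^R(\mathbf x,\mathbf y)\le L^R$, it suffices to bound the upper tail of $L^R$ and the lower tail of $L^R(\mathbf x,\mathbf y)$. Steps 1 and 2 use only $w\ge\frac12$, $t\ge w$ and $t\asymp w^{3/2}$.

\emph{Step 1: the upper tail.} Take a longest path in $R$, extended to the two sides. Join its ends to $(-t,0)$ and $(2t,0)$ by unrestricted longest paths. Given the points in $R$, each added piece has expected length at least $2t-Cw^2/t-Ct^{1/3}\ge2t-C\sqrt w$, by Lemma~\ref{lem:known}. So a copy of $L_{3t}$ has conditional expectation at least $L^R+4t-C\sqrt w$. Jensen's inequality gives $\|(L^R-2t)_+\|_p\le C\sqrt w$.

\emph{Step 2: endpoints on the same wall.} Take $z=1/\max H$. By Lemma~\ref{lem:bessel}, $\mu\asymp z\av H\asymp w^{-1/2}$, and
\[
2\mu-\Psi\le z\av{(1-\cos\theta)H}=\tfrac12z\av H(2-\nu)\le Cw^{-3/2}.
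\]
Let $\mathbf x$ and $\mathbf y$ be the two lower corners of $R$. Let $X'$ be the largest length from $\mathbf x$ to the right side, and $X''$ the largest length from the left side to $\mathbf y$. These have the same law. Proposition~\ref{prop:laplace} gives $\E e^{-\mu(X'-2t)}\le C$, so $\|(2t-X')_+\|_p\le C\sqrt w$.

Paths attaining $X'$ and $X''$ must meet. Exchanging their tails gives $X'+X''\le L^R(\mathbf x,\mathbf y)+L^R$. With Step 1 we get $\|(2t-L^R(\mathbf x,\mathbf y))_+\|_p\le C\sqrt w$.

\emph{Step 3: general endpoints.} We pass through the center $\mathbf c=(t/2,0)$. By symmetry it suffices to treat paths from $\mathbf x=(0,s_0)$ to $\mathbf c$ with $s_0\le0$. The segment from $\mathbf x$ to $\mathbf c$ has slope $\rho\le w/t\le\frac12$. The parallelogram of height $w/2$ above this segment lies in $R$.

A map $(x,y)\mapsto(cx,y/c)$ sends the segment to a segment parallel to the diagonal, of length
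\[
t'=\tfrac t2\sqrt{1-\rho^2}\ge\tfrac t2-C\sqrt w .
\]
It sends the band of height $w/2$ above the segment to a strip of width at least $w/2$. Step 2, with length $t'$ and width $w/2$, gives $\|(t-L^R(\mathbf x,\mathbf c))_+\|_p\le C\sqrt w$.
\end{proof}

\begin{lemma}\label{lem:compare}
If $R$ has width $w\ge1$ and length $n\ge2w^{3/2}$, then $\|L^R-L(n,w)\|_p\le C(p)\sqrt w$.
\end{lemma}

\begin{proof}
For $n\le6w^{3/2}$ apply Lemma~\ref{lem:block}. Otherwise split $R$ into $R_1,R_2,R_3$, where the outer rectangles have length $2w^{3/2}$. Let $\mathbf x,\mathbf y$ be the endpoints of a longest path across $R_2$, chosen as a function of the points in $R_2$. Then
\[
0\le L^R-L(n,w)\le\big[L^{R_1}-L^{R_1}((0,0),\mathbf x)\big]+\big[L^{R_3}-L^{R_3}(\mathbf y,(n,0))\big].
\]
Condition on the points in $R_2$ and apply Lemma~\ref{lem:block}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gauss}}\label{sec:gauss}

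By Lemma~\ref{lem:compare}, it suffices to prove each assertion for one of $L^R$ and $L(n,w)$. Note that $\sqrt w=o(\sigma\sqrt n)$ when $n/w^{3/2}\to\infty$.

\emph{The mean.} Divide the inequality of Proposition~\ref{prop:laplace} by $\mu(z)$ and let $z\to0$. Since $\Psi/\mu\to\nu$ and $z\av H/\mu\to2$, we get $|\E L^R-\nu n|\le C\sqrt w$.

\emph{The Gaussian limit.} Fix $q>0$ and choose $z$ so that $\mu(z)=q/(\sigma\sqrt n)$. Then $\mu\sqrt w\asymp(w^{3/2}/n)^{1/2}\to0$. By Lemma~\ref{lem:bessel} it follows that $z\max H=O(\mu\sqrt w)$ and $z\av H/2=\mu\,(1+O(\mu\sqrt w))$. Expand the logarithm in
\[
\Psi-\nu\mu=\tfrac12\av{(2\cos\theta-\nu)\log(1+zH)} .
\]
By Lemma~\ref{lem:bessel}, the linear term vanishes and the quadratic term is $-\frac12\sigma^2(z\av H/2)^2$. We also have $\av{|2\cos\theta-\nu|H}\le2(2-\nu)\av H\le C\av H/w$. So the remainder is at most $C(z\max H)^2z\av H/w=O(\mu^3)$. Hence $\Psi=\nu\mu-\frac12\sigma^2\mu^2+O(\mu^3)$, and Proposition~\ref{prop:laplace} yields
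\[
\log\E\exp\Big(-q\,\frac{L^R-\nu n}{\sigma\sqrt n}\Big)=\frac{q^2}2+O(n\mu^3+\mu\sqrt w)\longrightarrow\frac{q^2}2 .
\]
If moment generating functions converge on an open interval to the moment generating function of some law, then the laws converge, even when the interval does not contain $0$ \cite{MRS}. This proves the Gaussian limit.

\emph{The variance.} We use a dyadic decomposition, as in \cite[Section 8]{DJP}. Fix $w$ and $n$. Split a rectangle of length $2t$, where $t\ge n$, into halves $R'$ and $R''$. Let $L'$ and $L''$ be the corresponding independent copies of $L(t,w)$. Then
\[
0\le L(2t,w)-L'-L''\le(L^{R'}-L')+(L^{R''}-L''),
\]
so this defect has $L^2$ norm at most $C\sqrt w$. Iterating, $L(2^jn,w)$ is a sum $\Sigma_j$ of $2^j$ independent copies of $L(n,w)$, plus defects. The defects at any one scale are independent. Thus
\[
\var\big(L(2^jn,w)-\Sigma_j\big)^{1/2}\le C\sqrt w\sum_{i<j}2^{i/2}\le C\sqrt{2^jw}.
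\]
Center both variables, divide by $\sqrt{2^jn}$, and let $j\to\infty$. By the previous two paragraphs, the first converges in law to $N(0,\sigma^2)$. The second converges in law to $N(0,\var L(n,w)/n)$. By Fatou's lemma, a subsequential joint limit couples these two Gaussians within $L^2$ distance $C\sqrt{w/n}$. So their standard deviations differ by at most $C\sqrt{w/n}$, as claimed. \qed

\section{Proofs of Theorem~\ref{thm:crit} and Theorem~\ref{thm:main}}\label{sec:crit}

Let $w\to\infty$ with $n/w^{3/2}\to\tau$, and let $k=\lfloor2n+x\sqrt w\rfloor$. In Theorem~\ref{thm:exact} substitute
\[
\zeta=\tfrac12\xi\sqrt w\,e^{-2w}\quad(|\xi|=1),\qquad u=e^{-\eta/\sqrt w},\qquad \eta=\sqrt w\,(\rho+i\theta)\quad(|\theta|\le\pi).
\]
The critical points of $b$ solve $y+w(y^2-4)=0$ with $y=u+u^{-1}$. Two of them lie on the unit circle, and $b\to0$ at the other two. Hence $|\zeta|M\to(2e)^{-1/2}<\frac12$, and this contour is admissible. We have
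\begin{equation}\label{eq:scaled}
-\zeta b(u)=\xi\sqrt w\,\sinh(\eta/\sqrt w)\,e^{2w(\cosh(\eta/\sqrt w)-1)}\longrightarrow\xi\eta e^{\eta^2},
\end{equation}
locally uniformly in $\eta$. All bounds below are uniform in $\xi$.

\emph{Step 1: the exponential factor.} The function $y\mapsto\log\varphi_\zeta(e^{-iy/\sqrt w})$ converges to $g_\xi$. On $|y|\le\pi\sqrt w$, it and its first two derivatives are bounded by $Ce^{-cy^2}$. Integrating by parts twice gives
\[
\sqrt w\,|\kappa_j|\le\frac C{1+j^2/w},\qquad\text{and}\qquad \sqrt w\,\kappa_j\to\hat g_\xi(r)\ \text{ when }j/\sqrt w\to r .
\]
Riemann sums now give
\[
\sum_{j\ge1}j\kappa_j\kappa_{-j}\to\int_0^\infty r\hat g_\xi(r)\hat g_\xi(-r)\,dr,\qquad
\kappa_0+2\sum_{j\ge1}\kappa_ju^j\to2\int_0^\infty\hat g_\xi(r)e^{-r\eta}\,dr .
\]
The second sum is bounded on $|u|\le1$. By dominated convergence,
\[
k\kappa_0-n(\kappa_1+\kappa_{-1})=\av{(k-2n\cos\theta)\log\varphi_\zeta(e^{i\theta})}\to\frac1{2\pi}\int(x+\tau y^2)g_\xi(y)\,dy .
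\]
The limit is $x\hat g_\xi(0)-\tau\hat g''_\xi(0)$.

\emph{Step 2: zeros with bounded $\Rea\eta$.} By \eqref{eq:scaled}, for $0\le\rho\le2$,
\begin{equation}\label{eq:gaussbd}
|\zeta b(u)|\le C\exp\big(Cw\rho^2-cw\theta^2\big).
\end{equation}
So zeros with bounded $\Rea\eta$ have bounded $|\eta|$. The equation $\xi\eta e^{\eta^2}=1$ has only simple solutions, and none on the imaginary axis. By Hurwitz's theorem these zeros converge to the points of $\mathcal Z_\xi$, and every zero in $Z_\zeta$ has $\Rea\eta\ge c$. Hence $1/(\sqrt w(1-uv))$ is bounded on $Z_\zeta\times Z_{-\zeta}$, and it converges to $1/(\eta+\eta')$. At a zero,
\begin{equation}\label{eq:der}
u\varphi_\zeta'(u)=\coth(\eta/\sqrt w)+2w\sinh(\eta/\sqrt w),
\end{equation}
which is asymptotic to $\sqrt w\,(2\eta+\eta^{-1})$. Also $u^{k+1}e^{n(u^{-1}-u)}\to e^{\tau\eta^3/3-x\eta}$. Thus $K_\zeta(u,v)\to\mathcal K_\xi(\eta,\eta')$.

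\emph{Step 3: the other zeros.} Consider a zero with $\Rea\eta\ge2$. Then $\sqrt w\,|\sinh(\rho+i\theta)|\ge2$, so \eqref{eq:der} has modulus at least $\sqrt w$. Taking absolute values in $\zeta b(u)=-1$ gives $\cosh\rho\cos\theta\le1$, and hence $\sinh\rho\cos\theta\le\tanh\rho$. Therefore
\begin{equation}\label{eq:tail}
\sqrt w\,|f_\zeta(u)|\le C\exp\big(-2n(\rho-\tanh\rho)+|x|\sqrt w\rho\big).
\end{equation}
For $\rho\le1$, the exponent is at most $-c(\Rea\eta)^3+|x|\Rea\eta$. For $\rho\ge1$ and large $w$, it is at most $-cn\rho$.

We count zeros with Jensen's formula. Let $1\le r\le\sqrt w$. By \eqref{eq:gaussbd}, the mean of $\log|\varphi_\zeta|$ on the circle $\rho=2r/\sqrt w$ is at most $Cr^3/\sqrt w$. Its mean on the unit circle is $O(w^{-1/2})$, and its winding number there is zero. So there are at most $Cr^2$ zeros with $0<\Rea\eta\le r$. Similarly, for $r\ge1$ we have $\log|\varphi_\zeta|\le Cwe^{2r}$ on the circle $\rho=2r$, so there are at most $Cwe^{2r}$ zeros with $0<\rho\le r$. Combining these counts with \eqref{eq:tail},
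\[
\lim_{r\to\infty}\ \limsup_{w\to\infty}\sum_{u\in Z_\zeta:\ \Rea\eta\ge r}\sqrt w\,|f_\zeta(u)|=0 .
\]
Apply the criterion in Step 3 of Section~\ref{sec:exact}, with entries $1/(\sqrt w(1-uv))$ and weights $\sqrt wf_{\pm\zeta}$. It gives
\[
\pr\big(L(n,w)\le2n+x\sqrt w\big)\to F_\tau(x).
\]
The bounds are locally uniform in $x$, so $F_\tau$ is continuous. By Lemma~\ref{lem:block}, $(L(n,w)-2n)/\sqrt w$ is bounded in every $L^p$. Hence $F_\tau$ is a distribution function, and all moments converge.

\emph{Step 4: the limits in $\tau$.} Given a sequence $\tau_i$, take $n_i=\tau_iw_i^{3/2}$ with $w_i$ growing fast enough that $n_i\to\infty$, that $\tau_i/w_i\to0$, and that the uniform distance between $F_{\tau_i}$ and the distribution function of $(L(n_i,w_i)-2n_i)/\sqrt{w_i}$ tends to $0$. If $\tau_i\to0$, Lemma~\ref{lem:known} gives the Tracy--Widom limit. If $\tau_i\to\infty$, Theorem~\ref{thm:gauss} and \eqref{eq:asy} give the Gaussian limit.

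\emph{Step 5: $F_\tau$ is not Gaussian.} We follow the superadditivity argument of \cite[Lemma 2.2]{DJP}. Concatenating paths shows that $\chi_\tau$ stochastically dominates a sum of $j$ independent copies of $\chi_{\tau/j}$. By Step 4, $\pr(\chi_{\tau/j}>(\tau/j)^{1/3})\ge c$ for large $j$. Hence $\pr(\chi_\tau>\tau^{1/3}j^{2/3})\ge c^j$. For a Gaussian variable this probability would be at most $e^{-c'j^{4/3}}$ for large $j$. This completes the proof of Theorem~\ref{thm:crit}. \qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:gauss} and \eqref{eq:asy}, because $\sqrt w=o(n/w)$ and $w=o(n/\sqrt w)$. Part (3) is contained in Theorem~\ref{thm:crit}. In part (2), sufficiency follows from Theorem~\ref{thm:gauss}.

For necessity, suppose that $w\ne o(n^{2/3})$. Then $n/w^{3/2}\to\tau\in[0,\infty)$ along a subsequence. There an affine rescaling of $L$ converges to $F_\tau$ if $\tau>0$, and to $F_{\rm GUE}$ if $\tau=0$, by Lemma~\ref{lem:known}. These laws are non-degenerate and not Gaussian. By the convergence of types theorem, no affine rescaling of $L$ converges to $N(0,1)$.
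\end{proof}

\section{Open problems}

\begin{enumerate}
\item Is $\var L(n,w)=\sigma(w)^2n+O(w)$ for $n\ge2w^{3/2}$? Theorem~\ref{thm:gauss} gives the weaker error $O(n^{1/2}w^{1/4})$.
\item Proposition~\ref{prop:eigen} holds for every initial profile, but we evaluated the coefficients $c_S$ only for paths that start on the center line. What is the explicit critical law for other endpoints, or for $L^R$?
\item Can the method give joint laws at several times, or allow additional points on the two walls?
\item The Tracy--Widom distribution is expressed through the Painlev\'e II equation. Is there a similar description of $F_\tau$?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ACS} A.~Aggarwal, I.~Corwin and D.~Schmid. Periodic directed landscape. arXiv:2607.18104.

\bibitem{BDJ} J.~Baik, P.~Deift and K.~Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.} 12 (1999), 1119--1178.

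\bibitem{BLL} J.~Baik, Y.~Liao and Z.~Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964.

\bibitem{BL} J.~Baik and Z.~Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.} 71 (2018), 747--813.

\bibitem{Bar} G.~Barraquand. Integral formulas for two-layer Schur and Whittaker processes. arXiv:2409.08927.

\bibitem{BCY} G.~Barraquand, I.~Corwin and Z.~Yang. Stationary measures for integrable polymers on a strip. arXiv:2306.05983.

\bibitem{BB} R.~Basu and M.~Bhatia. Small deviation estimates and small ball probabilities for geodesics in last passage percolation. arXiv:2101.01717.

\bibitem{BG} R.~Basu and S.~Ganguly. Time correlation exponents in last passage percolation. arXiv:1807.09260.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.

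\bibitem{BoG} A.~B\"ottcher and S.~M.~Grudsky. \emph{Spectral Properties of Banded Toeplitz Matrices}. SIAM, 2005.

\bibitem{dBKR} N.~G.~de~Bruijn, D.~E.~Knuth and S.~O.~Rice. The average height of planted plane trees. In \emph{Graph Theory and Computing}, Academic Press, 1972, 15--22.

\bibitem{DEM} B.~Derrida, M.~R.~Evans and K.~Mallick. Exact diffusion constant of a one-dimensional asymmetric exclusion model with open boundaries. \emph{J. Stat. Phys.} 79 (1995), 833--874.

\bibitem{DJP} P.~S.~Dey, M.~Joseph and R.~Peled. Longest increasing path within the critical strip. \emph{Israel J. Math.}, doi:10.1007/s11856-023-2603-8. Numbering as in arXiv:1808.08407.

\bibitem{GP} U.~Godreau and S.~Prolhac. Spectral gaps of open TASEP in the maximal current phase. arXiv:2005.04461.

\bibitem{IW} M.~Ishikawa and M.~Wakayama. Minor summation formula of Pfaffians. \emph{Linear Multilinear Algebra} 39 (1995), 285--305.

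\bibitem{Joh} K.~Johansson. Transversal fluctuations for increasing subsequences on the plane. \emph{Probab. Theory Related Fields} 116 (2000), 445--456.

\bibitem{LM} A.~Lazarescu and K.~Mallick. An exact formula for the statistics of the current in the TASEP with open boundaries. arXiv:1104.5089.

\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik. Polynuclear growth and the Toda lattice. arXiv:2209.02643.

\bibitem{MRS} A.~Mukherjea, M.~Rao and S.~Suen. A note on moment generating functions. \emph{Statist. Probab. Lett.} 76 (2006), 1185--1189.

\bibitem{Pro16} S.~Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. \emph{Phys. Rev. Lett.} 116 (2016), 090601.

\bibitem{Pro24} S.~Prolhac. Approach to stationarity for the KPZ fixed point with boundaries. arXiv:2407.07012.

\bibitem{Sep} T.~Sepp\"al\"ainen. Increasing sequences of independent points on the planar lattice. \emph{Ann. Appl. Probab.} 7 (1997), 886--898.

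\bibitem{Ste} J.~R.~Stembridge. Nonintersecting paths, Pfaffians, and plane partitions. \emph{Adv. Math.} 83 (1990), 96--131.

\end{thebibliography}

\end{document}
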